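\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
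\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}

\title{Bounds on multiplicities of symmetric pairs of arbitrary Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\theta$ be an involution of an arbitrary connected Lie group $G$. We show that the $G^\theta$-invariant distribution vectors of any irreducible unitary representation of $G$ form a finite dimensional space. Its dimension is bounded in terms of the codimension $d$ of the nilradical of $G$ alone. For solvable groups, the optimal bound is $2^d$.

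It follows that, for every symmetric space $G/H$, the representation $L^2(G/H)$ is of type I and has bounded multiplicities, even when $G$ is not of type I. It also follows that all formally symmetric invariant differential operators on $G/H$ are essentially self-adjoint.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that symmetric spaces have bounded multiplicities, without assuming that the group is reductive, solvable, algebraic, or of type I:

\begin{introtheorem}[see \S\ref{ssec:ded} below]\label{thm:A}
One can find an increasing function $C:\N\to\N$ with the following property. Given
\begin{itemize}
\item a connected Lie group $G$ whose Lie algebra has a nilpotent ideal of codimension at most $d$,
\item an involution $\theta$ of $G$ and an open subgroup $H\subset G^\theta$,
\item a continuous character $\chi:H\to\R^\times$,
\item an irreducible unitary representation $\pi$ of $G$, with space of smooth vectors $\pi^\infty$,
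\end{itemize}
we have
$$\dim\Hom_H(\pi^\infty,\chi)\leq C(d).$$
\end{introtheorem}

This extends two basic facts of harmonic analysis on semisimple symmetric spaces to all symmetric spaces. We write $L^2(G/H)$ for the space of square integrable half-densities.

\begin{introcorollary}[see \S\ref{ssec:ded} below]\label{cor:B}
Let $G,H,d$ be as in Theorem \ref{thm:A}.
\begin{enumerate}
\item The representation $L^2(G/H)$ is of type I, and the multiplicities in its decomposition into irreducible representations are at most $C(d)$.
\item Every formally symmetric $G$-invariant differential operator on half-densities on $G/H$ is essentially self-adjoint on the smooth compactly supported ones.
\end{enumerate}
\end{introcorollary}

For solvable groups we determine the best constant.

\begin{introtheorem}[see \S\ref{ssec:ded} below]\label{thm:C}
If $G$ is solvable, then Theorem \ref{thm:A} and Corollary \ref{cor:B} hold with $2^d$ in place of $C(d)$. For every $d$, the value $2^d$ is attained in both statements.
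\end{introtheorem}

\subsection{Background and motivation}
By work of \'E.~Cartan and Gelfand, Riemannian symmetric spaces are multiplicity free. When $H$ is not compact, higher multiplicities occur, and one first has to know that they are finite. Results of this kind are available at the two ends of the class of Lie groups.
\begin{itemize}
\item For semisimple $G$ with finite center, van den Ban \cite{vdB} proved finiteness of multiplicities and essential self-adjointness. Kobayashi and Oshima \cite{KO} made the bound independent of $\pi$ and extended it to spherical spaces. Other proofs and extensions, based on $D$-modules, are in \cite{AGM,Kit1}.
\item For exponential solvable $G$, Benoist \cite{Ben} proved multiplicity one, and Lipsman \cite{Lip89} described the spectrum.
\item In between, there are criteria for finite multiplicity for special families of semidirect products; see \cite{Lip93}.
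\end{itemize}
We do not know of an earlier proof of finiteness for all real algebraic groups, or for all solvable groups.

The shape of Theorem \ref{thm:A} is suggested by a theorem of Aizenbud and Avni on finite groups \cite[Theorem A]{AA}. They bound the multiplicities of a finite symmetric pair in terms of $d$, provided that the group embeds in $\GL_d(\mathbb F_p)$ after dividing by a normal $p$-subgroup, with $p$ odd. The normal subgroup can be arbitrarily large. They deduce a bound for compact subgroups of $p$-adic linear algebraic groups, reductive or not. A bound for reductive $p$-adic groups of large residue characteristic was later given by Dagan \cite{Dag}. Theorem \ref{thm:A} shows that the principle of \cite{AA} holds for all connected Lie groups and their infinite dimensional representations, with the nilradical in the role of the $p$-radical.

\subsection{Sketch of the proof of Theorem \ref{thm:A}}
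We take the general plan from \cite{AA}: treat nilpotent groups by extracting square roots, pass to stabilizers by Clifford theory, and count the resulting orbits by a first cohomology set.

The number of Clifford steps that we need grows with the nilradical, so no step may lose a constant factor. To arrange this, we replace $G/H$ by the manifold $X(\Gamma)$ of \emph{all} involutions in the non-trivial coset of $\Gamma=G\rtimes\langle\theta\rangle$, and we allow twists by real line bundles. Let $\fa$ be a $\Gamma$-invariant abelian ideal. We show in \S\ref{sec:Clif} that, if multiplicity $m$ occurs on $X(\Gamma)$, then it occurs on $X(\Gamma_\alpha)$ for the twisted stabilizer $\Gamma_\alpha$ of some $\alpha\in\fa^*$. The reason is that the equations imposed by $\fa$ generate the full ideal of the submanifold $X(\Gamma_\alpha)$, so transversal derivatives do not contribute.

As in the orbit method (cf.\ \cite{Duf}), repeating this step leads to a group whose nilradical is zero or a Heisenberg algebra. The Weil representation removes the Heisenberg part. Up to bounded index, what remains is a product of a semisimple group and a possibly disconnected nilpotent group. We treat the first factor using a theorem of Kitagawa, and the second using Gelfand's trick. Orbits are counted only once, at the end.

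\subsection{Complications related to non-algebraic groups}
The orbits of $G$ in $\fa^*$ need not be locally closed, so an irreducible representation need not be induced from a stabilizer. We therefore do not try to describe $\pi$. Instead, we disintegrate the intertwining operators over $\fa^*$, as in \cite{Pen,Ber}, and keep a single fiber. A Fubini argument of a kind familiar from ergodic theory (cf.\ \cite[Appendix B]{Zim}) shows that the whole stabilizer acts on a suitable fiber.

In addition, the stabilizers can have infinitely many connected components. We prove in \S\ref{sec:H1} that their component groups have abelian subgroups whose index and number of generators are bounded in terms of $d$.

\subsection{Limitations of the result}
\begin{itemize}
\item The character $\chi$ has to be real. The center of the Heisenberg group is a symmetric subgroup, and its non-trivial unitary characters have infinite multiplicity. The Heisenberg group over $\mathbb F_p$ shows in the same way that \cite[Theorem A]{AA} does not extend to arbitrary twists.
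\item The involution cannot be replaced by a dimension condition on coadjoint orbits. Let $t\in\R$ act on $\C$ by $e^{(1+i)t}$, let $G=\R\ltimes\C$, and let $H$ be a real line in $\C$. All non-empty intersections of coadjoint orbits with $\fh^\perp$ are Lagrangian. Still, $L^2(G/H)$ has infinite multiplicities, because a spiral meets a line infinitely often.
\item Outside the solvable case, we do not compute $C(d)$.
\item We prove nothing about non-archimedean fields, which are the main concern of the conjecture in \cite{AA}.
\end{itemize}

\subsection{Structure of the paper}
In \S\ref{sec:not} we introduce graded groups and frames, and restate the main result as Theorem \ref{thm:main}.

In \S\ref{sec:prel} we list the facts on unitary representations that we use.

In \S\ref{sec:ss} and \S\ref{sec:nil} we treat semisimple groups and nilpotent groups.

In \S\ref{sec:H1} we bound component groups and numbers of classes of involutions.

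In \S\ref{sec:Heis} we treat groups with a Heisenberg nilradical.

In \S\ref{sec:Clif} we prove the reduction step, Proposition \ref{prop:Clif}.

In \S\ref{sec:pf} we combine these to prove all the results above.

\section{Conventions, notations, and reformulation of the main result}\label{sec:not}

\subsection{Conventions}
\begin{itemize}
\item Lie groups and manifolds are real and second countable, and may be disconnected. Hilbert spaces are separable. Involutions of groups may be trivial.
\item The identity component of $G$ is $G^\circ$, and its Lie algebra is $\fg$. The \emph{nilradical} of $\fg$ is its largest nilpotent ideal. The quotient by the nilradical is reductive.
\item $\Hom$ denotes continuous maps. For a unitary representation $\pi$, the space $\pi^{-\infty}\supset\pi$ of distribution vectors is the conjugate dual of $\pi^\infty$.
\item A \emph{real character} is a continuous homomorphism to $\R^\times$.
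\item For a real line bundle $\cL$ on $X$, we write $C_c^\infty(X,\cL)$ for the space of test sections of its complexification.
\end{itemize}

\subsection{Notations}
\begin{notation}
For a closed subgroup $H$ of a Lie group $G$, let $\nu(G,H)$ be the supremum of $\dim\Hom_H(\pi^\infty,\chi)$ over irreducible unitary representations $\pi$ of $G$ and real characters $\chi$ of $H$.
\end{notation}

\begin{definition}
A \emph{graded group} is a Lie group $\Gamma$ with a continuous homomorphism $\eps:\Gamma\to\{\pm1\}$. We put $\Gamma^+=\ker\eps$ and
$$X(\Gamma)=\{s\in\Gamma\mid \eps(s)=-1,\ s^2=1\}.$$
The group $\Gamma^+$ acts on $X(\Gamma)$ by conjugation.
\end{definition}

Let $\fg$ be the Lie algebra of $\Gamma$. For $s\in X(\Gamma)$, write $s\xi=\Ad(s)\xi$, and let $\fg^{\pm s}$ be the two eigenspaces. For small $\xi$, we have $\exp(\xi)s\in X(\Gamma)$ if and only if $\xi\in\fg^{-s}$, and then $\exp(\xi)s=\exp(\xi/2)\,s\exp(-\xi/2)$. So $X(\Gamma)$ is a closed submanifold of $\Gamma$, with components of possibly different dimensions. Its tangent space at $s$ is $\fg^{-s}$, and all $\Gamma^+$-orbits in it are open.

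\begin{definition}
Let a Lie group $G$ act on a manifold $X$, and let $m\geq1$. An \emph{$m$-frame} on $X$ is a triple $(\cL,\sigma,T)$, where
\begin{itemize}
\item $\cL$ is a $G$-equivariant real line bundle on $X$,
\item $\sigma$ is a non-zero unitary representation of $G$,
\item $T=(T_1,\dots,T_m):C_c^\infty(X,\cL)\to\sigma^{\oplus m}$ is a continuous $G$-map with dense image.
\end{itemize}
An $m$-frame of a graded group $\Gamma$ is an $m$-frame on the $\Gamma^+$-manifold $X(\Gamma)$.
\end{definition}

\subsection{Reformulation of the main theorem}
\begin{theorem}[main]\label{thm:main}
For a suitable increasing function $C:\N\to\N$, the following holds. Let $G$ be a connected and simply connected Lie group whose nilradical has codimension at most $d$, and let $\theta$ be an involution of $G$. Let $\Gamma=G\rtimes\{\pm1\}$ be the graded group in which $-1$ acts by $\theta$. If $\Gamma$ has an $m$-frame, then $m\leq C(d)$. If, moreover, $G$ is solvable, then $m\leq2^d$.
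\end{theorem}

\section{Preliminaries on unitary representations}\label{sec:prel}

The next two lemmas are standard.

\begin{lemma}\label{lem:std}
Let $\pi$ be a unitary representation of a Lie group $G$, and let $H\subset G$ be a closed subgroup.
\begin{enumerate}
\item\label{std:dense} A $G$-invariant subspace of $\pi^\infty$ that is dense in $\pi$ is dense in $\pi^\infty$.
\item\label{std:frob} Let $\cL$ be an equivariant real line bundle on $G/H$. There is a conjugate-linear isomorphism
$$\Hom_G(C_c^\infty(G/H,\cL),\pi)\cong\Hom_H(\pi^\infty,\chi_\cL),$$
where $\chi_\cL$ is the real character by which $H$ acts on the fiber of $\cL^*\otimes(\text{densities})$ at the base point. Every real character has the form $\chi_\cL$.
\item\label{std:index} If $\pi$ is irreducible and $G_1\subset G$ is an open subgroup of finite index $j$, then $\pi|_{G_1}$ is a sum of at most $j$ irreducible representations. Hence $\nu(G,H)\leq j\,\nu(G_1,H\cap G_1)$.
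\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2), see \cite{Pou,Car}. The map in (2) applies the adjoint operator to a smooth vector and evaluates the resulting smooth section at the base point.

For (3), let $p$ be a non-zero orthogonal projection commuting with $G_1$. By Schur's lemma, $\sum_{g\in G/G_1}\pi(g)p\pi(g)^{-1}$ is a scalar, and this scalar is at least $1$. For pairwise orthogonal projections, these scalars add up to at most $j$.
\end{proof}

\begin{lemma}[Gelfand--Kostyuchenko; see {\cite[\S1]{Ber}}]\label{lem:GK}
Let $E=C_c^\infty(X,\cL)$, and let $T:E\to\int^\oplus V_y\,d\mu(y)$ be a continuous linear map. There are continuous linear maps $T_y:E\to V_y$ such that, for every $\varphi\in E$, the section $y\mapsto T_y\varphi$ is Borel and represents $T\varphi$. If $T$ has dense image, then so does $T_y$ for almost all $y$.
\end{lemma}

The existence of $T_y$ follows from the nuclearity of $E$. The last claim holds because the image of $T$ lies in $\int^\oplus\overline{T_y(E)}\,d\mu(y)$. Note that $E$ has a countable sequentially dense subset. So an identity that is continuous in $\varphi$, and holds almost everywhere for each $\varphi$, holds for all $\varphi$ outside a single null set. The same applies to identities that are continuous in a group element.

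\begin{corollary}\label{cor:frame}
Let a Lie group $G$ act on a manifold $X$.
\begin{enumerate}
\item\label{fr:ind} If $\sigma$ is irreducible, then continuous $G$-maps $T_1,\dots,T_m:C_c^\infty(X,\cL)\to\sigma$ form a frame if and only if they are linearly independent.
\item\label{fr:irr} If $(\cL,\sigma,T)$ is an $m$-frame on $X$, then there is an $m$-frame $(\cL,\sigma',T')$ with $\sigma'$ irreducible. We can choose it so that every element of $G$ that acts on $\sigma$ by a scalar acts on $\sigma'$ by the same scalar.
\item\label{fr:sum} If all orbits are open and $(\cL,\sigma,T)$ is an $m$-frame on $X$, then there are real characters $\chi_x$ of the stabilizers $G_x$ with
$$m\leq\sum_{x\in G\backslash X}\dim\Hom_{G_x}(\sigma^\infty,\chi_x).$$
\end{enumerate}
\end{corollary}
\begin{proof}
The components of any frame are linearly independent. Together with Lemma \ref{lem:std}\eqref{std:frob}, this gives (3). If $\sigma$ is irreducible, then each closed invariant subspace of $\sigma\otimes\C^m$ has the form $\sigma\otimes W$, which gives (1).

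For (2), write $\sigma=\int^\oplus\sigma_y\,d\mu(y)$ with $\sigma_y$ irreducible. Such a decomposition exists whether or not $G$ is of type I \cite[\S8.5]{Dix}. Apply Lemma \ref{lem:GK}. For almost all $y$, the map $T_y$ is equivariant and has dense image in $\sigma_y^{\oplus m}$, and the condition on scalars holds.
\end{proof}

\section{A theorem of Kitagawa and its application}\label{sec:ss}

For semisimple groups with finite center, the bound we need is in \cite{KO}. We need it uniformly over all covering groups, so we use the following algebraic statement.

\begin{theorem}[Kitagawa]\label{thm:Kit}
Let $\mathbf S$ be a connected complex reductive group, and let $\mathbf K,\mathbf H$ be connected reductive subgroups. Denote the complex Lie algebras by $\fs,\fk,\fh$. Suppose that $\mathbf K$ has finitely many orbits on the flag variety of $\mathbf S$. Then the lengths of the $\cU(\fs)^{\mathbf H}$-modules
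$$V/\fh_\lambda V,\qquad \fh_\lambda=\{x-\lambda(x)\mid x\in\fh\},$$
are bounded. Here $\lambda$ ranges over the characters of $\fh$, and $V$ ranges over the simple $\fs$-modules that are sums of finite dimensional simple $\fk$-modules.
\end{theorem}

This is \cite[Theorem 1.4]{Kit1} in homological degree $0$, applied to the family of all such $V$ and the family of all characters of $\fh$. Both families are uniformly bounded in the sense of that paper; see \cite[\S7]{Kit1} and \cite[\S4.1]{Kit2}.

\begin{corollary}\label{cor:ss}
For a suitable increasing function $C_{ss}:\N\to\N$, every connected semisimple Lie group $S$ with an involution $\theta$ satisfies $\nu(S,(S^\theta)^\circ)\leq C_{ss}(\dim S)$.
\end{corollary}
\begin{proof}
In each dimension there are finitely many real semisimple Lie algebras with an involution, so we may fix one. Let $\fs$ be its complexification, and let $\mathbf S$ be the adjoint group. Let $\mathbf H$ and $\mathbf K$ be the identity components of the fixed groups of $\theta$ and of a Cartan involution. Symmetric subgroups have finitely many orbits on the flag variety.

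Let $\pi$ be an irreducible unitary representation of $S$. By \cite{HC}, which allows an infinite center, its $\fk$-finite vectors form a simple module $V$ as in Theorem \ref{thm:Kit}, and $V$ is dense in $\pi^\infty$. So it suffices to bound $\dim V/\fh_\lambda V$. Simple modules over a commutative $\C$-algebra of countable dimension are one dimensional. By Theorem \ref{thm:Kit}, it is therefore enough to show that
$$[u,u']\in\fh_\lambda\cU(\fs)\quad\text{for all }u,u'\in\cU(\fs)^{\mathbf H}.$$

Suppose first that $\lambda$ comes from an algebraic character of $\mathbf H$. Then $\cU(\fs)^{\mathbf H}/(\cU(\fs)^{\mathbf H}\cap\fh_\lambda\cU(\fs))$ acts faithfully, by invariant differential operators, on the regular sections of a line bundle on the affine spherical variety $\mathbf S/\mathbf H$. These sections form a multiplicity free $\mathbf S$-module, so the algebra is commutative. Such $\lambda$ are Zariski dense, and the required condition is closed in $\lambda$ by the Poincar\'e--Birkhoff--Witt theorem.
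\end{proof}

\section{Nilpotent groups}\label{sec:nil}

The first lemma is a version of Gelfand's trick for distribution vectors; compare \cite{Ben,vD}.

\begin{lemma}\label{lem:Gel}
Let $R$ be a nilpotent Lie group with an involution $\theta$, and let $H\subset R^\theta$ be an open subgroup. Put $P=\{p\in R\mid\theta(p)=p^{-1}\}$. If $R=PH$, then $\nu(R,H)\leq1$.
\end{lemma}
\begin{proof}
Since $R$ is nilpotent, each $\Ad(g)$ is unipotent. In particular, $R$ is unimodular. The set $P$ is the fixed manifold of $\iota(g)=\theta(g)^{-1}$. After left translation, its tangent space at $p$ is the image of $1-\Ad(p)^{-1}\theta$. The Lie algebra of $H$ is the image of $1+\theta$. The difference of these two operators is $-(1+\Ad(p)^{-1})\theta$, which is invertible. So $P$ is transversal to the cosets $gH$, and the multiplication map $P\times H\to R$ is a surjective submersion.

Let $\pi$ be irreducible and let $\chi$ be a real character of $H$. We have to show that the space
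$$M=\{u\in\pi^{-\infty}\mid\pi(h)u=\chi(h)u\text{ for all }h\in H\}$$
has dimension at most $1$. For $0\neq u\in M$, consider the generalized function $\Phi(g)=\langle\pi(g)u,u\rangle$. Since $\chi$ is real,
$$\Phi(h_1gh_2)=\chi(h_1)^{-1}\chi(h_2)\Phi(g),$$
and $\Phi\circ\iota$ satisfies the same identity. A generalized function with this equivariance can be restricted to the transversal $P$ \cite[\S8.2]{Hor}, and it is determined by its restriction. Since $\iota$ is the identity on $P$, we get $\Phi\circ\iota=\Phi$.

For $f\in C_c^\infty(R)$, put $f^\sharp=\bar f\circ\theta$. Then $(f^**f)\circ\iota=(f^\sharp)^**f^\sharp$, so $\|\pi(f)u\|=\|\pi(f^\sharp)u\|$. Hence $\pi(f)u\mapsto\pi(f^\sharp)u$ extends to an anti-unitary operator $J_u$ with $J_u\pi(g)=\pi(\theta(g))J_u$. Its extension to $\pi^{-\infty}$ fixes $u$.

By Schur's lemma, all the $J_u$ are proportional to a single operator $J$. So $J$ is conjugate-linear and injective, and it preserves every line in $M$. Suppose that $u,u'\in M$ are independent, with $Ju=au$ and $Ju'=bu'$. Applying $J$ to $u+tu'$ gives $\bar tb=ta$ for all $t\in\C$, which is impossible.
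\end{proof}

A disconnected nilpotent group may not have square roots. The next proof shows that it has enough of them on a subgroup of bounded index.

\begin{proposition}\label{prop:nil}
For a suitable increasing function $C_{nil}:\N\to\N$, we have $\nu(R,H)\leq C_{nil}(n)$ whenever
\begin{itemize}
\item $R$ is a nilpotent Lie group of class at most $3$, with an involution $\theta$,
\item $\pi_0(R)$ is generated by $n$ elements,
\item $H\subset R^\theta$ is an open subgroup of index at most $n$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $F$ be the free nilpotent group of class $3$ on $x,y$, and let $\theta$ exchange $x$ and $y$. In the rational Mal'cev completion of $F$, put
$$p(t)=(x^ty^{-t})^{1/2},\qquad h(t)=p(t)^{-1}x^t.$$
Then $\theta(p(t))=p(t)^{-1}$. Since $y^t=p(t)^{-2}x^t$, we also have $\theta(h(t))=h(t)$. The logarithms of $p(t)$ and $h(t)$ are polynomials in $t$ with rational coefficients and no constant term. The set $\log F$ contains a lattice of the rational Lie algebra \cite[Chapter 6]{Seg}. So there is a positive integer $e=e(n)$ for which $p(e)$ and $h(e)^{1/n!}$ lie in $F$.

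For $g\in R$, apply the equivariant homomorphism $F\to R$ given by $x\mapsto g$, $y\mapsto\theta(g)$. All $n!$-th powers in $R^\theta$ lie in $H$. Thus $g^e\in PH$, with $P$ as in Lemma \ref{lem:Gel}.

By a lemma of Mal'cev \cite[Chapter 6]{Seg}, there is $e'$, depending only on $e$, such that every product of $e'$-th powers in a nilpotent group of class at most $3$ is an $e$-th power. Let $R_1\lhd R$ be generated by the $e'$-th powers. Then $R^\circ\subset R_1\subset PH$. The group $R/R_1$ has $n$ generators, class at most $3$, and exponent dividing $e'$, so its order is bounded in terms of $n$. The group $R_2=R_1H$ is $\theta$-stable, and $R_2=(P\cap R_2)H$. Lemmas \ref{lem:Gel} and \ref{lem:std}\eqref{std:index} give $\nu(R,H)\leq[R:R_2]$.
\end{proof}

\section{Bounds on $\pi_0$ and on $H^1$}\label{sec:H1}

\begin{definition}
A discrete group is \emph{$n$-small} if it has an abelian subgroup of index at most $n$ that is generated by $n$ elements.

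A subgroup of a connected Lie group $G$ is \emph{$\Ad$-algebraic} if it has the form $\Ad^{-1}(B)$, where $B$ is the group of real points of an algebraic subgroup of $\GL(\fg)$.
\end{definition}

Subgroups and quotients of $n$-small groups are $n$-small. We use the existence and conjugacy of maximal compact subgroups in Lie groups with finitely many components, and the fact that they are deformation retracts \cite[Chapter XV]{Hoc}.

\begin{lemma}\label{lem:Jordan}
For a suitable increasing function $J:\N\to\N$, the following holds. Let $L$ be a connected Lie group whose Levi subalgebras have dimension at most $d$, and let $B$ be a closed subgroup with finitely many components. Then $\pi_1(L/B)$ has an abelian subgroup of index at most $J(d)$ that is generated by $J(d)+\dim M$ elements, where $M$ is a maximal compact subgroup of $L$.
\end{lemma}
\begin{proof}
Choose $M$ to contain a maximal compact subgroup $M_B$ of $B$. Then $\pi_1(L/B)=\pi_1(M/M_B)$. This is the component group of the preimage of $M_B$ in the universal cover $M_{ss}\times\R^t$ of $M$. Here $M_{ss}$ is compact semisimple of dimension at most $d$, so it embeds in a unitary group $U(n)$ with $n$ depending only on $d$.

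By Lee's supplement theorem \cite[Chapter 6]{HM}, some finite subgroup $\Phi\subset M_B$ meets every component. Its preimage $\widetilde\Phi\subset M_{ss}\times\R^t$ is discrete and maps onto $\pi_1(M/M_B)$. The projection of $\widetilde\Phi$ to $M_{ss}$ is finite, because it is finite modulo the center. By Jordan's theorem, this projection has an abelian subgroup of index bounded in terms of $n$. The preimage of that subgroup in $\widetilde\Phi$ is abelian. It is an extension of a discrete subgroup of $\R^t$ by a finite abelian subgroup of $U(n)$, so it has $n+t$ generators.
\end{proof}

\begin{proposition}\label{prop:pi0}
For a suitable increasing function $C_{\pi_0}:\N\to\N$, the following holds. Let $G$ be a connected and simply connected Lie group whose nilradical $\fn$ has codimension at most $d$. Let $G_B=\Ad^{-1}(B)$ be an $\Ad$-algebraic subgroup.
\begin{enumerate}
\item The group $\pi_0(G_B)$ is $C_{\pi_0}(d)$-small.
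\item If $G$ is solvable, then $\pi_0(G_B)\cong\Z^a$ with $a\leq d$, and $G_B\cap\exp\fn$ is connected.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\pi_0(G_B)=\pi_1(G/G_B)$. Let $L$ be the identity component, in the Lie topology, of the Zariski closure of $\Ad(G)$ in $\GL(\fg)$. Replace $B$ by $B\cap L$, which still has finitely many components.

Let $\fs$ be a Levi subalgebra of $\fg$, and let $D\subset\Ad(G)$ be the analytic subgroup with Lie algebra $\ad(\fs+\fn)$. This Lie algebra is algebraic, because $\fs$ is semisimple and $\ad\fn$ consists of nilpotent operators. It contains $[\ad\fg,\ad\fg]$, which by Chevalley's theorem is the derived algebra of the Lie algebra of $L$. Thus $D$ is closed and normal in $L$, and $L/D$ is abelian. In particular, the Levi subalgebras of $L$ and of $D$ have dimension at most $d$. The group $DB$ is open in the real points of an algebraic group, so it is closed.

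Consider the connected abelian Lie groups $A=G/\Ad^{-1}(DB)$ and $A'=L/DB$. We have $\dim A\leq d$. The homomorphism $A\to A'$ is injective, so it is injective on Lie algebras, and hence on fundamental groups. The map $G/G_B\to L/B$ is a map of fiber bundles over $A\to A'$. Since $D\subset\Ad(G)$, it identifies the fibers, both being the connected manifold $F=D/(D\cap B)$. As $\pi_2(A)=\pi_2(A')=0$, we get a commutative diagram with exact rows
$$
\begin{array}{ccccccccc}
1&\to&\pi_1(F)&\to&\pi_1(G/G_B)&\to&\pi_1(A)&\to&1\\
&&\|&&\downarrow&&\downarrow\\
1&\to&\pi_1(F)&\to&\pi_1(L/B)&\to&\pi_1(A')&\to&1.
\end{array}
$$
So $\pi_1(G/G_B)$ embeds in $\pi_1(L/B)$. By Lemma \ref{lem:Jordan}, it has an abelian subgroup $\Lambda$ of index at most $J(d)$.

A compact subgroup of $D$ meets the unipotent group $\exp(\ad\fn)$ trivially, so its dimension is at most $d$. By Lemma \ref{lem:Jordan} again, $\pi_1(F)$ is $(J(d)+d)$-small. Hence $\Lambda\cap\pi_1(F)$ has $2(J(d)+d)$ generators. Since $\pi_1(A)\cong\Z^a$ with $a\leq d$, this proves (1).

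If $G$ is solvable, then $D$ is unipotent and $D\cap B$ is an algebraic subgroup of it. So $F$ is contractible and $\pi_1(G/G_B)=\pi_1(A)$. Also $F=\exp\fn/(G_B\cap\exp\fn)$, so $G_B\cap\exp\fn$ is connected.
\end{proof}

For a graded group $\Gamma$, let $h^1(\Gamma)$ be the number of $\Gamma^+$-orbits in $X(\Gamma)$. If $s\in X(\Gamma)$, then $h^1(\Gamma)=|H^1(\langle s\rangle,\Gamma^+)|$.

\begin{lemma}\label{lem:H1}
Let $\Gamma$ be a graded group in which all compact tori have dimension at most $r$.
\begin{enumerate}
\item\label{H1:pi0} $h^1(\Gamma)\leq2^r\,h^1(\pi_0(\Gamma))$.
\item\label{H1:small} If $\pi_0(\Gamma^+)$ is $n$-small, then $h^1(\pi_0(\Gamma))\leq(2n)!\,2^n$.
\item\label{H1:quot} Let $K\lhd\Gamma$ be closed and connected, and let $s\in X(\Gamma)$. Then the image of $(\Gamma^+)^s$ in $(\Gamma^+/K)^s$ is open and has index at most $2^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
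Let $K$ and $s$ be as in (3). We claim that the involutions in $Ks$ form at most $2^r$ classes under $K$. Let $M\rtimes\langle s\rangle$ be a maximal compact subgroup of $K\rtimes\langle s\rangle$. Every involution in $Ks$ is $K$-conjugate to one in $Ms$. Every element of $Ms$ is $M$-conjugate to an element $ts$, with $t$ in a fixed maximal torus of $(M^s)^\circ$ \cite[\S IV.4]{BtD}. Since $(ts)^2=t^2$, the claim follows.

Taking $K=\Gamma^\circ$ gives (1). For (3), the preimage of $(\Gamma^+/K)^s$ in $\Gamma^+$ acts on the set of $K$-classes of involutions in $Ks$, and the stabilizer of the class of $s$ is $K(\Gamma^+)^s$. Openness is seen on Lie algebras.

For (2), take the normal core in $\pi_0(\Gamma)$ of the given abelian subgroup. It is an abelian group $\Lambda$ with $n$ generators and index at most $(2n)!$. If $s$ is an involution, then the $\Lambda$-classes of involutions in $\Lambda s$ are indexed by $\ker(1+s)/(1-s)\Lambda$. This group has $n$ generators and is killed by $2$.
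\end{proof}

\section{The case of a Heisenberg nilradical}\label{sec:Heis}

\begin{definition}
Let $Q$ be a Lie group with an involution $\theta$ and an irreducible unitary representation $\sigma$. Let $\fu$ be the nilradical of $\fq$, and let $\fz$ be the center of $\fu$. We call $(Q,\theta,\sigma)$ \emph{reduced} if
\begin{itemize}
\item $\dim\fz\leq1$ and $[\fu,\fu]\subset\fz$,
\item $Q$ acts trivially on $\fz$, and $\theta$ acts on $\fz$ by $-1$,
\item $\sigma(\exp\zeta)=e^{i\alpha(\zeta)}$ for $\zeta\in\fz$, where $\alpha:\fz\to\R$ is linear and injective.
\end{itemize}
\end{definition}

In this section, $(Q,\theta,\sigma)$ is reduced. Choose a $\theta$-stable complement $V$ of $\fz$ in $\fu$; it may be zero. The form $\alpha([\cdot,\cdot])$ on $V$ is symplectic, and $\theta$ changes its sign. So the eigenspaces $V^\pm$ of $\theta$ are Lagrangian.

Let $Q_V$ be the stabilizer of $V$ in $Q$. For $g\in Q$, the space $\Ad(g)V$ is the graph of a linear map $V\to\fz$, and this map equals $[v,\cdot]$ for a unique $v\in V$. Hence $(v,g)\mapsto\exp(v)g$ is a diffeomorphism $V\times Q_V\to Q$. In particular,
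$$\pi_0(Q_V)=\pi_0(Q),\qquad\fq_V/\fz\cong\fq/\fu.$$

Let $\widetilde Q_V$ be the pullback of the metaplectic double cover $\Mp(V)\to\Sp(V)$ to $Q_V$. If $V=0$, let $\widetilde Q_V=Q_V$. Conjugation by $\theta|_V$ lifts to an involution of $\Mp(V)$, so $\theta$ lifts to an involution of $\widetilde Q_V$.

Let $\omega$ be the Schr\"odinger--Weil representation on $L^2(V^-)$; see \cite{Fol}. The Stone--von Neumann theorem gives a factorization $\sigma=\omega\otimes\rho$. Here $\exp\fu$ acts on the first factor only, $\widetilde Q_V$ acts on both, and $\rho$ is an irreducible unitary representation of $\widetilde Q_V$. An element $g\in\Mp(V)$ that preserves $V^+$ and $V^-$ acts by
$$(\omega(g)f)(x)=\eta(g)f(g^{-1}x),$$
where $\eta$ is a character with $\eta^4>0$.

\begin{lemma}\label{lem:Weil}
Let $H\subset Q^\theta$ be an open subgroup with a real character $\chi$, and let $\widetilde H$ be the preimage of $H\cap Q_V$ in $\widetilde Q_V$. Then $\Hom_H(\sigma^\infty,\chi)$ embeds in $\Hom_{\widetilde H}(\rho^\infty,\chi\eta^{-1})$.
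\end{lemma}
\begin{proof}
Let $\ell\in\Hom_H(\sigma^\infty,\chi)$ and $w\in\rho^\infty$. Then $f\mapsto\ell(f\otimes w)$ is a tempered distribution on $V^-$. An element $v\in V^+\subset\fh$ acts in $\omega$ as multiplication by $il_v$, where $l_v$ runs over all real linear forms on $V^-$. So the distribution is annihilated by the functions $il_v-d\chi(v)$.

Since $d\chi$ is real, the distribution vanishes unless $d\chi|_{V^+}=0$. In that case it is a multiple of the delta function at $0$. Thus $\ell(f\otimes w)=f(0)\ell'(w)$, with $\ell'\in\Hom_{\widetilde H}(\rho^\infty,\chi\eta^{-1})$. By Lemma \ref{lem:std}\eqref{std:dense}, the vectors $f\otimes w$ with $f$ Schwartz span a dense subspace of $\sigma^\infty$. So $\ell'$ determines $\ell$.
\end{proof}

\begin{proposition}\label{prop:Heis}
For a suitable increasing function $C_{red}:\N\to\N$, we have $\dim\Hom_H(\sigma^\infty,\chi)\leq C_{red}(n)$ whenever
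\begin{itemize}
\item $(Q,\theta,\sigma)$ is reduced, $\dim\fq/\fu\leq n$, and $\pi_0(Q)$ is $n$-small,
\item $Q$ acts on the center of $\fq/\fu$ through a group of order at most $n$,
\item $H\subset Q^\theta$ is an open subgroup of index at most $n$, and $\chi$ is a real character of $H$.
\end{itemize}
\end{proposition}
\begin{proof}
In this proof, ``bounded'' means bounded in terms of $n$. Put $W=\widetilde Q_V$ and
$$H'=\{g\in W^\theta\cap\widetilde H\mid\eta(g)>0\}.$$
This is an open subgroup of index at most $4n$ in $W^\theta$, and $\chi\eta^{-1}$ is real on it. By Lemma \ref{lem:Weil}, it suffices to bound $\nu(W,H')$.

\emph{Step 1: the component group.} The group $\pi_0(W)$ is a central extension of $\pi_0(Q)$ by a group of order at most $2$. In the preimage of an abelian subgroup of $\pi_0(Q)$, all squares are central. So $\pi_0(W)$ is $n'$-small with $n'$ bounded. Taking a normal core, we find a $\theta$-stable normal abelian subgroup $\Lambda\subset\pi_0(W)$ of bounded index, with a bounded number of generators.

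\emph{Step 2: a product subgroup.} Let $\fq_V=\fs+\fr$ be a Levi decomposition. Since $\fq_V/\fz$ is reductive, $\fr/\fz$ is its center and $[\fq_V,\fr]\subset\fz$. Since $\fz$ is central and $\fs$ is perfect, we get $[\fs,\fr]=0$. So $\fs$ and $\fr$ are characteristic ideals.

Let $S$ be the analytic subgroup of $\fs$, with its own Lie topology. There are finitely many possibilities for $\fs$. So $|\pi_0(\Aut\fs)|$ is bounded, and so is the number of generators of the center $Z(S)$.

Let $R$ consist of the elements of $W$ that act trivially on $\fs$ and on $\fr/\fz$, and whose component lies in $\Lambda$. This is a closed, normal, $\theta$-stable subgroup with Lie algebra $\fr$, and it commutes with $S$. The group $SR$ is open, and
$$[W:SR]\leq|\pi_0(\Aut\fs)|\cdot n\cdot[\pi_0(W):\Lambda].$$
We have $R\cap W^\circ=Z(S)R^\circ$. So $\pi_0(R)$ is an extension of a subgroup of $\Lambda$ by a quotient of $Z(S)$, and it has a bounded number of generators. Moreover,
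$$[R,R]\subset Z(S)R^\circ,\qquad[R,Z(S)R^\circ]\subset\exp\fz,\qquad[R,\exp\fz]=1.$$
Thus $R$ is nilpotent of class at most $3$.

\emph{Step 3: the two factors.} Put $H_1=(S^\theta)^\circ$ and $H_2=H'\cap R$. By Lemma \ref{lem:std}\eqref{std:index}, it remains to bound $\nu(S\times R,H_1\times H_2)$. The group $S$ is of type I \cite{HC}, so each irreducible unitary representation of $S\times R$ has the form $\rho_1\otimes\rho_2$.

Let $\ell$ be a functional on its smooth vectors that is equivariant for a real character $\chi_1\otimes\chi_2$. Let $\ell_1,\dots,\ell_k$ be a basis of $\Hom_{H_1}(\rho_1^\infty,\chi_1)$, which is finite dimensional by Corollary \ref{cor:ss}. On the dense subspace $\rho_1^\infty\otimes\rho_2^\infty$, we can write $\ell=\sum\ell_i\otimes\ell_i'$ with $\ell'_i\in\Hom_{H_2}(\rho_2^\infty,\chi_2)$. Therefore
$$\nu(S\times R,H_1\times H_2)\leq\nu(S,H_1)\,\nu(R,H_2).$$
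This is bounded by Corollary \ref{cor:ss} and Proposition \ref{prop:nil}.
\end{proof}

In the solvable case we can be more precise.

\begin{proposition}\label{prop:Heis.solv}
Let $(Q,\theta,\sigma)$ be reduced. Suppose that $Q^\circ$ is solvable and simply connected, that $Q/\exp\fu$ is abelian, and that $\Lambda=\pi_0(Q)$ is free abelian of finite rank. Put $\Lambda^\pm=\{\lambda\in\Lambda\mid\theta\lambda=\pm\lambda\}$. Then, for every real character $\chi$ of $Q^\theta$,
$$\dim\Hom_{Q^\theta}(\sigma^\infty,\chi)\leq[\Lambda:\Lambda^++\Lambda^-].$$
\end{proposition}
\begin{proof}
Analytic subgroups of $Q^\circ$ are closed and simply connected. So $Z=\exp\fz$ is a closed central vector subgroup, and $A=Q_V/Z\cong Q/\exp\fu$ is isomorphic to $\R^b\times\Lambda$. In particular, $Q_V$ is nilpotent. Define $A^\pm$ in the same way as $\Lambda^\pm$.

Commuting elements of $\Sp(V)$ have commuting lifts, even to the universal cover. Indeed, suppose that $ghg^{-1}=h\zeta$, with $\zeta$ in the kernel of the covering map. The rotation number \cite{BG} is conjugation invariant, additive on commuting pairs, and injective on this kernel. So $\zeta=1$.

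It follows that $A\to\Sp(V)$ lifts to $\Mp(V)$. Using a lift, we view $\rho$ as an irreducible representation of $Q_V$, and $\eta$ as a character of $A^+$. Extend $\eta/|\eta|$ to a unitary character $\kappa$ of $A$. Then Lemma \ref{lem:Weil} embeds $\Hom_{Q^\theta}(\sigma^\infty,\chi)$ in
$$\Hom_{Q_V^\theta}\big((\rho\otimes\kappa)^\infty,\chi|\eta|^{-1}\big).$$
So its dimension is at most $\nu(Q_V,Q_V^\theta)$.

Let $R\subset Q_V$ be the preimage of $\Lambda^++\Lambda^-$. Since $A^\circ$ is a vector space, $R$ is also the preimage of $A^++A^-$. If $g$ lies over $A^+$, then $\theta(g)=g\zeta$ with $\zeta\in Z$, and $g\zeta^{1/2}$ is fixed by $\theta$. If $g$ lies over $A^-$, then the central element $g\theta(g)\in Z$ is both fixed and inverted by $\theta$, so $\theta(g)=g^{-1}$. Thus Lemma \ref{lem:Gel} applies to $(R,Q_V^\theta)$. By Lemma \ref{lem:std}\eqref{std:index},
$$\nu(Q_V,Q_V^\theta)\leq[Q_V:R]=[\Lambda:\Lambda^++\Lambda^-].\qedhere$$
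\end{proof}

\section{Clifford theory}\label{sec:Clif}

The following proposition makes no assumption on the orbits of $\Gamma^+$ in $(\fa/\fk)^*$, and it leaves $m$ unchanged.

\begin{proposition}\label{prop:Clif}
Let $\Gamma$ be a graded group with Lie algebra $\fg$. Let $\fk\subset\fa$ be $\Gamma$-invariant ideals of $\fg$ with $[\fa,\fa]\subset\fk$. Suppose that $\Gamma$ has an $m$-frame $(\cL,\sigma,T)$ in which $\exp\fk$ acts trivially on $\sigma$. Then there is $\alpha\in(\fa/\fk)^*$ such that the graded group
$$\Gamma_\alpha=\{\gamma\in\Gamma\mid\gamma\alpha=\eps(\gamma)\alpha\}$$
has an $m$-frame in which $\exp\xi$ acts by the scalar $e^{i\alpha(\xi)}$, for every $\xi\in\fa$.
\end{proposition}
\begin{proof}
Put $X=X(\Gamma)$ and $E=C_c^\infty(X,\cL)$.

\emph{Step 1: choice of $\alpha$.} The operators $\sigma(\exp\xi)$ form a unitary representation of the vector group $\fa/\fk$. Let $\mathsf P$ be its spectral measure on $(\fa/\fk)^*$. Write the space of $\sigma$ as $\int^\oplus V_\alpha\,d\mu(\alpha)$, where $\mu$ is a finite measure and $V_\alpha\neq0$ almost everywhere. For $g\in\Gamma^+$ we have $\sigma(g)\mathsf P(\Omega)\sigma(g)^{-1}=\mathsf P(g\Omega)$, so $\mu$ is quasi-invariant.

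Lemma \ref{lem:GK} gives continuous maps $T_\alpha=(T_{1,\alpha},\dots,T_{m,\alpha}):E\to V_\alpha^{\oplus m}$. For $\Phi=(\varphi_j)\in E^m$, put
$$q_\alpha(\Phi)=\Big\|\sum_jT_{j,\alpha}\varphi_j\Big\|^2.$$
For every Borel set $\Omega$ and every $g\in\Gamma^+$,
$$\int_\Omega q_\alpha(\Phi)\,d\mu(\alpha)=\Big\|\mathsf P(\Omega)\sum_jT_j\varphi_j\Big\|^2=\int_{g\Omega}q_\beta(g\Phi)\,d\mu(\beta).$$
Write $q\sim q'$ if $q$ is a positive multiple of $q'$. Changing variables in the last integral, we see that, for each $g$,
\begin{equation}\label{eq:prop}
q_{g\alpha}\circ g\sim q_\alpha
\end{equation}
for almost all $\alpha$. The factor is a Radon--Nikodym derivative.

The function $q_\beta(g\Phi)$ is Borel in $\beta$ and continuous in $g$, so it is jointly Borel. Condition \eqref{eq:prop} can be tested on countably many $\Phi$. Hence it defines a Borel set of pairs $(g,\alpha)$. By Fubini's theorem, we can fix one $\alpha$ such that
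\begin{enumerate}
\item[(a)] $V_\alpha\neq0$, and $T_\alpha$ has dense image;
\item[(b)] $T_\alpha(\exp(\xi)\varphi)=e^{i\alpha(\xi)}T_\alpha\varphi$ for all $\xi\in\fa$ and $\varphi\in E$;
\item[(c)] \eqref{eq:prop} holds for almost all $g\in\Gamma^+$, with respect to Haar measure.
\end{enumerate}

\emph{Step 2: the stabilizer acts on $V_\alpha$.} Let $h\in\Gamma_\alpha^+$. By (c), there is $g$ such that \eqref{eq:prop} holds for both $g$ and $gh$. Since $h\alpha=\alpha$,
$$q_\alpha\sim q_{gh\alpha}\circ gh=(q_{g\alpha}\circ g)\circ h\sim q_\alpha\circ h.$$
So $q_\alpha\circ h=\delta(h)^2q_\alpha$ for a positive character $\delta$ of $\Gamma_\alpha^+$. Evaluating at one $\Phi$ with $q_\alpha(\Phi)\neq0$ shows that $\delta$ is continuous.

By (a), the space $V_\alpha$ is the Hausdorff completion of $E^m$ with respect to $q_\alpha$. So there is a unitary representation $\sigma_\alpha$ of $\Gamma_\alpha^+$ on $V_\alpha$ such that
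\begin{equation}\label{eq:equiv}
T_{j,\alpha}(h\varphi)=\delta(h)\sigma_\alpha(h)T_{j,\alpha}\varphi\qquad(1\leq j\leq m).
\end{equation}
It is strongly continuous, since the action on $E$ is. The group $\Gamma_\alpha^+$ contains $\exp\fa$, and (b) gives $\sigma_\alpha(\exp\xi)=e^{i\alpha(\xi)}$.

\emph{Step 3: $T_\alpha$ kills every section that vanishes on $Y=X(\Gamma_\alpha)$.} For $\xi\in\fa$, define a real function on $X$ by $F_\xi(s)=\alpha(\xi+s\xi)$. The common zero set of these functions is $\{s\in X\mid s\alpha=-\alpha\}=Y$.

Choose a basis $(\xi_i)$ of $\fa$, write $\xi+s\xi=\sum_if_i(s)\xi_i$, and consider the operator
$$D_\xi\varphi=\sum_i\xi_i\cdot(f_i\varphi)$$
on $E$. Its first order part vanishes at every $s$, because $\xi+s\xi$ lies in the Lie algebra $\fg^s$ of the stabilizer of $s$. So $D_\xi$ is multiplication by a smooth function $\lambda_\xi$. This function is real, because $\cL$ is real. The operator $D_\xi$ does not depend on the basis, so $\lambda_{g\xi}(gsg^{-1})=\lambda_\xi(s)$ for $g\in\Gamma^+$. Hence the common zero set $X'$ of the $\lambda_\xi$ is a union of orbits, and so it is open.

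Differentiating (b), we get $T_\alpha(D_\xi\varphi)=T_\alpha(iF_\xi\varphi)$. That is,
\begin{equation}\label{eq:ideal}
T_\alpha\big((\lambda_\xi-iF_\xi)\varphi\big)=0\qquad(\xi\in\fa,\ \varphi\in E).
\end{equation}
By a partition of unity, it is enough to show the following: near each $s\in X$, every smooth function vanishing on $Y$ lies in the ideal generated by the functions $\lambda_\xi-iF_\xi$.

If $s\notin Y\cap X'$, then one of these functions is non-zero at $s$, and there is nothing to prove. Let $s\in Y\cap X'$. Then all $\lambda_\xi$ vanish near $s$. In the chart $x\mapsto\exp(x)s$, $x\in\fg^{-s}$, we have
$$F_\xi(\exp(x)s)=(\alpha-\exp(x)\alpha)(\xi).$$
So the common kernel of the differentials $d_sF_\xi$ is $\{x\in\fg^{-s}\mid x\cdot\alpha=0\}$, which is the tangent space $T_sY$. Therefore some of the $F_\xi$ form a system of local coordinates transversal to the submanifold $Y$. By Hadamard's lemma, they generate its ideal near $s$.

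\emph{Step 4: conclusion.} The restriction map $E\to C_c^\infty(Y,\cL|_Y)$ has a continuous linear section. By Step 3, $T_\alpha$ factors through a continuous map $T':C_c^\infty(Y,\cL|_Y)\to V_\alpha^{\oplus m}$. By (a) and \eqref{eq:equiv}, the triple $(\cL|_Y\otimes\delta^{-1},\sigma_\alpha,T')$ is the required frame.
\end{proof}

\section{Proof of the main theorem}\label{sec:pf}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\fn$ be the nilradical of $\fg$.

\emph{Step 1: reduction to a Heisenberg nilradical.} Consider the pairs $(\Delta,\fk)$ such that
\begin{itemize}
\item $\Delta\subset\Gamma$ is a closed subgroup, and $\Delta^+=\Delta\cap G$ is $\Ad$-algebraic in $G$,
\item $\fk$ is a $\Delta$-invariant ideal of the Lie algebra $\fd$ of $\Delta$,
\item $\Delta$ has an $m$-frame in which $\exp\fk$ acts trivially.
\end{itemize}
One such pair is $(\Gamma,0)$. Choose a pair with $\dim\fd/\fk$ minimal. Let $K$ be the analytic subgroup of $\fk$. Its closure is normal in $\Delta$ and acts trivially in the frame, so $K$ is closed by minimality. Put $\fq=\fd/\fk$.

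Let $\fa/\fk$ be a $\Delta$-invariant abelian ideal of $\fq$, and let $\alpha$ be given by Proposition \ref{prop:Clif}. View $\alpha$ as a form on $\fa$. Preserving $\fa$ and $\alpha$ is an algebraic condition on an element of $\GL(\fg)$. So $(\Delta_\alpha,\ker\alpha)$ is again a pair as above. By minimality, $\ker\alpha=\fk$ and $\Delta_\alpha$ is open in $\Delta$. In particular, for any minimal pair,
\begin{equation}\label{eq:min}
\text{every $\Delta$-invariant abelian ideal of $\fq$ has dimension at most $1$.}
\end{equation}

Let $\fu$ be the nilradical of $\fq$, and let $\fz$ be its center. Apply the preceding paragraph to $\fa/\fk=\fz$, and replace $\Delta$ by $\Delta_\alpha$. This does not change $\fq$, and the pair remains minimal. Now $\Delta$ acts on $\fz$ through $\eps$. By Corollary \ref{cor:frame}\eqref{fr:irr}, $\Delta$ has an $m$-frame whose representation $\sigma$ is an irreducible representation of $Q=\Delta^+/K$, on which $\fz$ acts through the injective form $i\alpha$.

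We claim that $[\fu,\fu]\subset\fz$. We may assume that $\fu\neq0$, so that $\dim\fz=1$. Let $\fz_2/\fz$ be the center of $\fu/\fz$. By the Jacobi identity, $\fz_2$ commutes with $[\fu,\fu]$. So $\fz+(\fz_2\cap[\fu,\fu])$ is an invariant abelian ideal, and by \eqref{eq:min} it equals $\fz$. Thus the derived algebra of $\fu/\fz$ meets the center of $\fu/\fz$ trivially. An ideal of a nilpotent Lie algebra with this property is zero, and the claim follows.

Hence $(Q,s,\sigma)$ is reduced for every $s\in X(\Delta)$. Let $H_s$ be the image of $(\Delta^+)^s$ in $Q^s$. By Corollary \ref{cor:frame}\eqref{fr:sum},
\begin{equation}\label{eq:sum}
m\leq\sum_{s\in\Delta^+\backslash X(\Delta)}\dim\Hom_{H_s}(\sigma^\infty,\chi_s)
\end{equation}
for some real characters $\chi_s$ of $H_s$. Here we used that a character of $(\Delta^+)^s$ which is non-trivial on $K^s$ contributes nothing.

\emph{Step 2: the reductive quotient.} The nilpotent ideal $\fd\cap\fn$ of $\fd$ maps into $\fu$. So $\fq/\fu$ is a quotient of the image $\bar\fd$ of $\fd$ in $\fg/\fn$, and $\dim\fq/\fu\leq d$. We show that $Q$ acts on the center of $\fq/\fu$ through a group of order at most $d!$.

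Write $\fg/\fn=\fs\oplus\fc$, with $\fs$ semisimple and $\fc$ central. The group $G$ acts trivially on $\fc$. Let $\fr$ be the radical of $\bar\fd$. It maps onto the center of $\fq/\fu$. It has at most $d$ distinct weights on the composition factors of $(\fg/\fn)\otimes\C$, and $\Delta^+$ permutes these weights. Let $\fr_0$ be the set of elements of $\fr\cap\fs$ on which all the weights vanish. An element of $\Delta^+$ that fixes each weight acts trivially on $\fr/\fr_0$.

It remains to check that $\fr_0$ maps to zero in $\fq/\fu$. Its elements are nilpotent elements of $\fs$. So they act nilpotently on the successive quotients of $\fg\supset\fn\supset[\fn,\fn]\supset\cdots$, which are $\fg/\fn$-modules. Hence the preimage of $\fr_0$ in $\fd$ is an ideal consisting of $\ad$-nilpotent elements. By Engel's theorem it is nilpotent, so it maps into $\fu$.

\emph{Step 3: the general bound.} The group $\exp\fn$ is closed, nilpotent and simply connected, so it has no non-trivial compact subgroup. Thus compact tori in $G$ have dimension at most $d$. Put $c=C_{\pi_0}(d)$. By Proposition \ref{prop:pi0}, the group $\pi_0(Q)=\pi_0(\Delta^+)$ is $c$-small. By Lemma \ref{lem:H1}, the sum \eqref{eq:sum} has at most $2^{d+c}(2c)!$ terms, and each $H_s$ is open of index at most $2^d$ in $Q^s$. Proposition \ref{prop:Heis} now gives
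$$m\leq C(d):=2^{d+c}\,(2c)!\;C_{red}\big(\max(c,\,d!,\,2^d)\big).$$

\emph{Step 4: solvable groups.} Suppose that $G$ is solvable. Then it has no non-trivial compact torus, and $Q^\circ=\Delta^\circ/K$ is simply connected. By Proposition \ref{prop:pi0}, the group $\Lambda=\pi_0(\Delta^+)$ is free abelian of rank at most $d$, and $\Delta^+\cap\exp\fn$ is connected. The latter group contains all commutators of $\Delta^+$ and maps into $\exp\fu$. So $Q/\exp\fu$ is abelian.

All $s\in X(\Delta)$ induce the same involution of $\Lambda$. By Lemma \ref{lem:H1} with $r=0$, we have $H_s=Q^s$, and \eqref{eq:sum} has at most $h^1(\pi_0(\Delta))=[\Lambda^-:(1-s)\Lambda]$ terms. By Proposition \ref{prop:Heis.solv}, each term is at most $[\Lambda:\Lambda^++\Lambda^-]$. The map $1-s$ identifies $\Lambda/(\Lambda^++\Lambda^-)$ with $(1-s)\Lambda/2\Lambda^-$. Therefore
$$m\leq[\Lambda^-:(1-s)\Lambda]\cdot[(1-s)\Lambda:2\Lambda^-]=[\Lambda^-:2\Lambda^-]\leq2^d.\qedhere$$
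\end{proof}

\subsection{Deduction of Theorem \ref{thm:A}, Corollary \ref{cor:B}, and Theorem \ref{thm:C}}\label{ssec:ded}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Replacing $H$ by $H^\circ$ can only enlarge the space in question. We can then pass to the universal cover of $G$. The fixed group of an involution of a simply connected Lie group is connected \cite[Chapter IV, \S3]{Loo}. So we may assume that $G$ is simply connected and $H=G^\theta$. Then $G/H$ is an open and closed orbit in $X(\Gamma)$, where $\Gamma=G\rtimes\{\pm1\}$.

Suppose that $\Hom_H(\pi^\infty,\chi)$ contains $m$ independent elements. By Lemma \ref{lem:std}\eqref{std:frob} and Corollary \ref{cor:frame}\eqref{fr:ind}, they give an $m$-frame on $G/H$. Extend the line bundle trivially to the other orbits, and extend the map by zero. This is an $m$-frame of $\Gamma$, so $m\leq C(d)$ by Theorem \ref{thm:main}.
\end{proof}

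\begin{proof}[Proof of Corollary \ref{cor:B}]
Let $\cN$ be the von Neumann algebra of operators on $L^2(G/H)$ that commute with $G$. Suppose that $\cN$ contains $m$ non-zero, pairwise orthogonal, equivalent projections. Then $L^2(G/H)$ has a subrepresentation $\sigma^{\oplus m}$ with $\sigma\neq0$. Projecting the smooth compactly supported half-densities onto it gives an $m$-frame on $G/H$. By Corollary \ref{cor:frame}(\ref{fr:irr},\ref{fr:sum}) and Theorem \ref{thm:A}, we get $m\leq C(d)$. By the type decomposition of von Neumann algebras, $\cN$ is a direct sum of algebras of types $\mathrm I_j$ with $j\leq C(d)$. This is statement (1).

For (2), let $\bar D$ be the closure of the operator. The operators $\bar D\pm i$ are closed, densely defined and injective. They have closed ranges and commute with $G$. Their polar decompositions give isometries in $\cN$ from $L^2(G/H)$ onto these ranges. By (1), the algebra $\cN$ is finite, so every isometry in it is unitary. Thus $\bar D\pm i$ are onto, and $\bar D$ is self-adjoint.
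\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For the upper bounds, use the last statement of Theorem \ref{thm:main} in the two proofs above.

For sharpness, let $G_1=\R\ltimes\C$, where $t\in\R$ acts by $e^{it}$, and let $\theta(t,z)=(-t,\bar z)$. The nilradical has codimension $1$, and $H_1=G_1^\theta$ is the real line in $\C$. The formula
$$(\pi(t,z)f)(\phi)=e^{i\operatorname{Re}(ze^{-i\phi})}f(\phi-t)$$
defines an irreducible unitary representation on $L^2(\R/2\pi\Z)$. The evaluations at $\phi=\pm\pi/2$ are independent $H_1$-invariant functionals on its smooth vectors. Moreover,
$$L^2(G_1/H_1)\cong\int_\R^\oplus\operatorname{Ind}_\C^{G_1}\big(e^{iy\operatorname{Im}z}\big)\,dy,$$
and rotation by the angle $\pi$ identifies the parts $y>0$ and $y<0$. So multiplicity $2$ occurs in both statements. Taking $G=G_1^d$ gives multiplicity $2^d$.
\end{proof}

\end{document}
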